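# Radiative transport without angular cutoff, and quantum diffusion, in a static random medium with long-range correlations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the Schrödinger equation on $\mathbb R^d$, $d\ge2$, with a weak, time-independent, stationary Gaussian potential whose correlations decay like an arbitrarily small power of the distance. We prove that the Wigner transform converges in probability, for all kinetic times, to the solution of the linear Boltzmann equation. For slowly decaying correlations this equation has an infinite total cross-section. Our error estimate remains valid polynomially beyond the kinetic time, and for isotropic media it yields the heat equation. The proof uses no perturbation series. It combines Morawetz and dilation identities with Gaussian integration by parts.

## 1. Introduction

### 1.1 Setting

Let $d\ge 2$, and let $V$ be a real, centered, stationary Gaussian field on $\mathbb R^d$ with covariance $R(x-x')=\mathbb E V(x)V(x')$. We assume that, for some $m>0$,
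$$|\partial^\alpha R(x)|\le C_\alpha\langle x\rangle^{-m-|\alpha|}\qquad\text{for all }\alpha. \tag{1.1}$$
Decreasing $m$ if necessary, we take $m\in(0,1)$. A dyadic decomposition shows that $\hat R(p)=\int e^{-ip\cdot x}R(x)\,dx$ is a nonnegative integrable function, with
$$|\partial^\alpha\hat R(p)|\le C_{\alpha,n}|p|^{m-d-|\alpha|}\langle p\rangle^{-n}\qquad\text{for all }\alpha,n. \tag{1.2}$$

Put $D=-i\nabla$, $e(k)=|k|^2/2$, $H_0=e(D)$ and $\varepsilon=\lambda^2$. Almost surely $V$ grows sublinearly, so $H_0+\lambda V$ is essentially self-adjoint on $C_c^\infty$. For deterministic initial data $\psi$, which may depend on $\lambda$, let
$$\psi(t)=e^{-it(H_0+\lambda V)}\psi,\qquad W_t(a)=\langle\psi(t/\varepsilon),\mathrm{Op}_\varepsilon(a)\psi(t/\varepsilon)\rangle .$$
Here $\mathrm{Op}_\varepsilon(a)=a^w(\varepsilon x,D)$ is the Weyl quantization, so $W_t$ is the kinetically rescaled Wigner transform. Inner products are antilinear in the first argument.

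On $\mathcal X=\mathbb R^d\times(\mathbb R^d\setminus\{0\})$ define $\mathcal B=k\cdot\nabla_x+\mathcal L$, where
$$\mathcal La(x,k)=(2\pi)^{1-d}\int \hat R(k-k')\,\delta(e(k)-e(k'))\,\big(a(x,k')-a(x,k)\big)\,dk'. \tag{1.3}$$
A *solution of the linear Boltzmann equation* is a family $(\mu_t)_{t\ge0}$ of positive measures on $\mathcal X$, of mass at most one, such that
$$\mu_t(a)=\mu_0(a)+\int_0^t\mu_s(\mathcal Ba)\,ds\qquad\text{for all }a\in C_c^\infty(\mathcal X). \tag{1.4}$$
It exists and is determined by $\mu_0$ (Lemma 7.1).

The basic example is $R(x)=\langle x\rangle^{-m}$. On each energy sphere the kernel in (1.3) then behaves like $|k-k'|^{-(d-1)-\theta}$, with $\theta=1-m$. The total cross-section is infinite, and $\mathcal L$ has fractional order $\theta$. Every $\theta\in(0,1)$ occurs. A stationary field of finite variance cannot give $\theta\geq1$, since its spectral measure is finite.

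### 1.2 Results

**Theorem 1 (kinetic limit).** Assume (1.1). Suppose that $\|\psi\|=1$ and that $W_0(a)\to\mu_0(a)$ as $\lambda\to0$ for all $a\in C_c^\infty(\mathcal X)$, where $\mu_0$ is a probability measure on $\mathcal X$. Then, for all $t_0<\infty$ and $a\in C_c^\infty(\mathcal X)$,
$$\sup_{0\le t\le t_0}|W_t(a)-\mu_t(a)|\longrightarrow0\quad\text{in probability.}$$

**Theorem 2 (diffusion).** There is $\kappa'=\kappa'(d,m)>0$ with the following property. Assume (1.1), that $R$ is radial, and that $\hat R$ does not vanish identically near $0$. Let $\delta=\delta_\lambda\to0$ with $\delta\ge\lambda^{\kappa'}$. Suppose that $\|\psi\|=1$ and $\langle\psi,\mathrm{Op}_{\varepsilon\delta}(a)\psi\rangle\to\mu_0(a)$ for all $a\in C_c^\infty(\mathcal X)$, where $\mu_0$ is a probability measure on $\mathcal X$. Then, for all $t_0<\infty$ and $\varphi\in C_c^\infty(\mathbb R^d)$,
$$\sup_{0\le t\le t_0}\left|\int\varphi(\varepsilon\delta x)\Big|\psi\Big(\frac t{\varepsilon\delta^2},x\Big)\Big|^2dx-\int\big(e^{t\mathsf D(|k|)\Delta}\varphi\big)(x)\,d\mu_0(x,k)\right|\longrightarrow0$$
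in probability. The diffusion coefficient is
$$\mathsf D(r)=\frac{r^2}{d\,\nu_1(r)},\qquad \nu_1(r)=(2\pi)^{1-d}r^{d-2}\int_{S^{d-1}}\hat R(r(\vartheta-\vartheta'))(1-\vartheta\cdot\vartheta')\,d\vartheta' .$$

For example, every fixed normalized $\psi\in L^2$ is allowed in both theorems. Both follow from one quantitative estimate. Write
$$a(x,k)=\int\hat a(\xi,y)e^{i(\xi\cdot x+y\cdot k)}d\xi\,dy,\qquad \|a\|_N=\int\langle(\xi,y)\rangle^N|\hat a|\,d\xi\,dy .$$

**Theorem 3.** Assume (1.1). There are $\kappa>0$ and $N<\infty$, depending only on $d$ and $m$, such that the following holds. Let $J\subset(0,\infty)$ be a compact interval, and suppose that
$$\|\psi\|\le1,\qquad\||x|\psi\|\le\lambda^{-3},\qquad\operatorname{supp}\hat\psi\subset e^{-1}(J). \tag{1.5}$$
Let $a\in C_c^\infty(\mathcal X)$ be supported in $\mathbb R^d\times e^{-1}(J)$. Then, for every $n$,
$$\mathbb P\left(\sup_{0\le t\le\lambda^{-\kappa}}\Big|W_t(a)-W_0(a)-\int_0^tW_s(\mathcal Ba)\,ds\Big|>\lambda^\kappa\|a\|_N\right)\le C_{n,J,R}\,\lambda^n .$$

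### 1.3 Previous work and what is new

*Long-range media.* Gomez [11] derived a transport equation with a non-integrable kernel of order $\theta\in(0,1)$. His potential is a Markov process in time, and his martingale argument relies on that time dependence. The related works [2, 12] also use time-dependent potentials. The energy-conserving equation with a singular kernel, which is the one expected in a static medium, was studied by Gomez, Pinaud and Ryzhik [13]. They took it as their starting point and proved regularity and a diffusion limit.

*Static short-range media.* The Boltzmann limit is due to Spohn [21] for short kinetic times and to Erdős and Yau [10] for all kinetic times. Self-averaging on the lattice is due to Chen [7] and Butz [5]. Diffusion in expectation was proved by Erdős, Salmhofer and Yau [9]; see also Hernández [15]. Black, Drogin and Hernández [3] obtained time-averaged diffusive bounds with high probability, on longer time scales, for independent Gaussian lattice potentials. The preprint [18] announces absolutely continuous spectrum for independent uniform lattice potentials. All these works concern independent or rapidly decorrelating potentials, for which the total cross-section is finite.

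To my knowledge, no derivation of (1.4) with an infinite cross-section from a static Schrödinger equation was known, even in expectation or for short kinetic times. Theorem 1 gives one for all $\theta\in(0,1)$, all $d\ge2$ and all kinetic times, with self-averaging for pure states. Theorem 2 gives a diffusive limit for such media, with no averaging over time or disorder. We have not optimized $\kappa$, and we do not claim to improve the time scales of [3] for short-range potentials.

### 1.4 Method

In the basic example, the phase $\lambda\int_0^{1/\varepsilon}V(sk)\,ds$ collected along a ray has variance of order $\lambda^{-2\theta}$. The number of collisions in one kinetic time is therefore a power of $1/\lambda$, which obstructs expansions around the free motion.

We work instead with commutators. They involve $\nabla V$, whose covariance with $V$ is $\nabla R$, and $\nabla R$ is integrable along lines. There are four steps.

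1. A Morawetz identity and a bootstrap show that a wave spends a time of order at most $\ell$ in a cube of side $\ell$ (Section 3).
2. The Stein–Tomas theorem then shows that its occupation density cannot concentrate on a curve (Section 4).
3. The dilation identity, together with a cancellation due to stationarity, shows that the resolvent is locally close to the free resolvent (Section 5).
4. One more integration by parts gives the kinetic equation (Section 6).

Several ideas are borrowed. Controlling recollisions by $L^p$ bounds and a local law for the full resolvent is the strategy of [3]. The a priori bounds there come from a perturbative comparison with the free operator, which we have to avoid. The multipliers are classical [17, 19]. The trace argument in Section 3 adapts the proof of the noncommutative Khintchine inequality [4, 22]. Lemma 2.1 is the usual moment recursion of random matrix theory; see for example [14].

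## 2. Conventions and two tools

Throughout, $\lambda$ is small. The exponents $C,c>0$ depend only on $d$ and $m$ and may change from line to line. We fix a compact interval $I\subset(0,\infty)$ containing $J$ in its interior. Implicit constants may depend on $I$, $J$ and $R$. Cubes are parallel to the axes and have side at least $1$, and $jQ$ denotes the concentric dilate of $Q$.

**Truncation.** Let $\Lambda=\lambda^{-20}$ and $\chi(x)=\chi_1(x/\Lambda)$. Here $\chi_1$ is smooth, takes values in $[0,1]$, equals $1$ for $|x|\le1$, and vanishes for $|x|\ge2$. Put
$$U=\chi V,\qquad H=H_0+\lambda U .$$
The truncation is removed in Section 6.4.

**Domination.** For a random variable $X$ and a deterministic $b>0$, we write $X\prec b$ if
$$\|X\|_{L^n(\mathbb P)}\le C_{n,\gamma}\lambda^{-\gamma}b\qquad\text{for all }n<\infty,\ \gamma>0,$$
uniformly in the other parameters. This relation is preserved by sums, products, integrals, and maxima over $\lambda^{-C}$ variables.

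By stationarity and the finiteness of Gaussian moments on a unit cube,
$$\|V\|_{C^1(|x|\le3\Lambda)}\prec1,\qquad \sup_x\langle x\rangle^{-1/2}|V(x)|\prec1 .$$
The event $\Omega_0=\{\sup_{|x|\le3\Lambda}|V|\le\lambda^{-1/4}\}$ thus has probability $1-O(\lambda^n)$ for every $n$. On it, $\|\lambda U\|_\infty\le\lambda^{3/4}$.

The quantities we estimate for $H$ are polynomially bounded in $\lambda^{-1}$ and $\|V\|_{C^1(|x|\le3\Lambda)}$. We may therefore assume $\Omega_0$ whenever we deduce a $\prec$ bound from a pathwise estimate. Integration by parts is always performed on the whole probability space.

**Resolvents.** For $z=E+i\eta$ with $\lambda^3\le\eta\le1$, set
$$G=(H-z)^{-1},\qquad G_0=(H_0-z)^{-1},\qquad \Gamma=|H-z|^{-1/2},\qquad\|u\|_z=\|\Gamma^{-1}u\|,$$
$$M=M(z)=1+\sup_Q\frac{\|1_Q\Gamma\|^2}{\operatorname{side}(Q)},\qquad q=1+\frac{\lambda^2}\eta .$$
We have $G=\Gamma O\Gamma$, where $O$ is a unitary function of $H$. For a cube $Q$ of side $\ell$ it follows that
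$$\|u\|^2\le\eta^{-1}\|u\|_z^2,\qquad\|1_Qu\|^2\le M\ell\|u\|_z^2,\qquad\|1_QG1_Q\|\le\min(M\ell,\eta^{-1}). \tag{2.1}$$
Also $\|Gf\|_z=\|G^*f\|_z=\|\Gamma f\|$. We shall use the Caccioppoli inequality, valid for bounded $z\in\mathbb C$:
$$\|\nabla u\|_{L^2(2Q)}\lesssim\|u\|_{L^2(3Q)}+\|(H_0-z)u\|_{L^2(3Q)}. \tag{2.2}$$

### Schur products

Write $S\in\mathcal S^{-s}$ if $|\partial^\alpha S|\lesssim\langle x\rangle^{-s-|\alpha|}$ for $|\alpha|\le d+1$. If $s>0$, a smooth dyadic partition gives $S=\sum_{\ell=1,2,4,\dots}S_\ell$, with $\operatorname{supp}S_\ell\subset\{|x|\le2\ell\}$ and $\|\hat S_\ell\|_{L^1}\lesssim\ell^{-s}$. For a bounded operator $B$, let
$$S\circ B=(2\pi)^{-d}\int\hat S(p)\,e^{ip\cdot x}Be^{-ip\cdot x}\,dp .$$
This is the operator with kernel $S(x-x')B(x,x')$. If $\mathcal Q_\ell$ is a tiling by cubes of side $\ell$, the support property gives
$$S\circ B=(2\pi)^{-d}\sum_\ell\int\hat S_\ell(p)\sum_{Q\in\mathcal Q_\ell}e^{ip\cdot x}1_QB1_{5Q}e^{-ip\cdot x}\,dp. \tag{2.3}$$
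The cubes $5Q$ have bounded overlap, so
$$\|S\circ B\|\lesssim\sum_\ell\ell^{-s}\sup_{Q\in\mathcal Q_\ell}\|1_{5Q}B1_{5Q}\|. \tag{2.4}$$
By (2.1) we obtain the following bounds, which also hold for $G^*$:
$$\|S\circ G\|\lesssim M\quad(S\in\mathcal S^{-1-m}),\qquad\|S\circ G\|\lesssim M\eta^{m-1}\quad(S\in\mathcal S^{-m}). \tag{2.5}$$

### Integration by parts

Let $\mathcal D_{x'}$ denote the functional derivative with respect to $V(x')$. If $Y$ is a field depending linearly on $V$, and $\mathsf C(x,x')=\mathbb EY(x)V(x')$, then
$$\mathbb E[Y(x)\Phi]=\int\mathsf C(x,x')\,\mathbb E[\mathcal D_{x'}\Phi]\,dx'. \tag{2.6}$$

We apply this, integrated in $x$, to $L^1(dx)$-valued functionals built from resolvents or propagators of $H$. These are smooth in $U\in L^\infty$ and have polynomially bounded derivatives. To justify (2.6) for them, expand $V=\sum g_jv_j$ and $Y=\sum g_jY_j$ in independent standard Gaussians $g_j$, and integrate by parts in each $g_j$. In our applications $\sum v_j^2$ and $\sum Y_j^2$ are bounded functions. Hence $\sum_j Y_jBv_j$ converges weakly, for each bounded $B$, to the operator with kernel $\mathsf C(x,x')B(x,x')$.

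**Lemma 2.1.** Let $Z=F+\int Y(x)K(x)\,dx$, where $Z$ and $K$ are smooth functionals of this kind. Define
$$\mathrm{Div}=\iint\mathsf C(x,x')\,\mathcal D_{x'}K(x)\,dx\,dx',\qquad\mathrm{Cross}=\iint|\mathsf C(x,x')|\,|K(x)|\,|\mathcal D_{x'}Z|\,dx\,dx' .$$
If $F+\mathrm{Div}\prec b$ and $\mathrm{Cross}\prec b^2$, then $Z\prec b$.

*Proof.* Apply (2.6) to $\mathbb E|Z|^{2n}=\mathbb E[(F+\int YK)Z^{n-1}\bar Z^n]$. This gives
$$\mathbb E|Z|^{2n}\le\mathbb E\big[|F+\mathrm{Div}|\,|Z|^{2n-1}\big]+(2n-1)\,\mathbb E\big[\mathrm{Cross}\,|Z|^{2n-2}\big].$$
Hölder's inequality concludes the proof. ∎

## 3. A Morawetz bound down to the kinetic scale

**Proposition 3.1.** For $\lambda^3\le\eta\le1$ we have $\sup_{E\in I}M(E+i\eta)\prec q$.

The proof uses a trace inequality. For a family of operators $A=(A_Q)$, put
$$[A]^2=\max\Big(\Big\|\sum_QA_Q^*A_Q\Big\|,\Big\|\sum_QA_QA_Q^*\Big\|\Big).$$
If $X\ge0$ is compact and $i,j\geq 0$ are integers with $i+j\ge1$, then
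$$\Big|\sum_Q\operatorname{Tr}(X^iB_QX^jA_Q)\Big|\le[A]\,[B]\operatorname{Tr}X^{i+j}. \tag{3.1}$$
To see this, expand in an eigenbasis of $X$, with eigenvalues $x_r$. Use $x_r^ix_s^j\le(ix_r^{i+j}+jx_s^{i+j})/(i+j)$. Then apply Cauchy–Schwarz in $(Q,s)$ to the first resulting sum, and in $(Q,r)$ to the second.

Next, let $\alpha_Q$, $Q\in\mathcal Q_\ell$, be functions with $|\alpha_Q|\le1_{5Q}$. Then
$$\sum_Q\|\Gamma\alpha_Q\Gamma f\|^2\lesssim M\ell\sum_Q\|1_{5Q}\Gamma f\|^2\lesssim M\ell\eta^{-1}\|f\|^2 .$$
The same holds for the adjoints, so
$$[(\Gamma\alpha_Q\Gamma)_Q]\lesssim(M\ell/\eta)^{1/2}. \tag{3.2}$$

*Proof of Proposition 3.1.* Fix $E\in I$ and $\gamma\in(0,1/2)$.

**Step 1: an operator inequality.** For $x_0\in\mathbb R^d$ and $L\ge1$, let
$$\varrho=(L^2+|x-x_0|^2)^{1/2},\qquad\omega=L^2\varrho^{-3},\qquad A=\tfrac12(\nabla\varrho\cdot D+D\cdot\nabla\varrho).$$
Then $|\nabla\varrho|\le1$, $\nabla^2\varrho\ge\omega$, and $|\Delta^2\varrho|+|\Delta\omega|\lesssim L^{-2}\omega$.

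Work on $\Omega_0$, and let $u=Gf$ with $\|f\|=1$. Then $\|u\|_{H^1}\lesssim\eta^{-1}$. The Morawetz identity is
$$i\langle Hu,Au\rangle-i\langle Au,Hu\rangle=\int\nabla\bar u\cdot\nabla^2\varrho\,\nabla u-\frac14\int\Delta^2\varrho\,|u|^2-\lambda\int\nabla\varrho\cdot\nabla U\,|u|^2 .$$
Since $Hu=zu+f$, the left side equals $2\eta\langle u,Au\rangle-2\operatorname{Im}\langle f,Au\rangle$, which is $O(\eta^{-1})$. Pairing the equation with $\omega u$ and taking real parts gives
$$\int(E-\lambda U)\,\omega|u|^2=\frac12\int\omega|\nabla u|^2-\frac14\int\Delta\omega\,|u|^2+O(\eta^{-1}).$$

Combine these two identities. If $L$ exceeds a constant $L_0(I)$, the terms containing $\Delta^2\varrho$, $\Delta\omega$ and $\lambda U\omega$ can be absorbed. The part $V\nabla\chi$ of $\nabla U$ contributes $O(1)$. With
$$X=G^*\omega G,\qquad Y=\chi\,\nabla\varrho\cdot\nabla V,$$
we obtain
$$E\,X\le\zeta_0+\lambda G^*YG, \tag{3.3}$$
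where $\zeta_0=O(\eta^{-1})$ is a positive scalar. Off $\Omega_0$, (3.3) holds with a polynomially bounded $\zeta_0$. Thus it holds always, with $\zeta_0\prec\eta^{-1}$.

**Step 2: self-improvement.** We claim that
$$\eta\ge\lambda^{2-2\gamma}\ \text{ and }\ M(z)\prec\lambda^{-\gamma}\quad\Longrightarrow\quad\|X\|\prec\eta^{-1}. \tag{3.4}$$
Since $\int\omega^d\lesssim1$, the Kato–Seiler–Simon inequality [20, Theorem 4.1] bounds the Schatten $2d$-norm of $\omega^{1/2}\langle D\rangle^{-2}$ by a constant. Hence $\operatorname{Tr}X^d\prec\eta^{-2d}$. For $n>2d$, (3.3) gives
$$E\,\mathbb E\operatorname{Tr}X^{n+1}\le\mathbb E[\zeta_0\operatorname{Tr}X^n]+\lambda\,\mathbb E\operatorname{Tr}(X^nG^*YG).$$
Integrate by parts in the last term. The covariance is $\mathsf C(x,x')=\chi(x)\nabla\varrho(x)\cdot\nabla R(x-x')$, and $\nabla R\in\mathcal S^{-1-m}$. Under a variation $v$ of $V$,
$$\dot G=-\lambda G\chi vG,\qquad\dot X=-\lambda(G^*\chi vX+X\chi vG).$$

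If the derivative falls on one of the two resolvents next to $Y$, it produces a Schur product of $\nabla R$ with $G$ or $G^*$. By (2.5), these terms are $O(\lambda^2M\eta^{-2}\operatorname{Tr}X^n)$.

If the derivative falls on a factor $X$, decompose the covariance by (2.3). At scale $\ell$ we get a superposition, of total weight $O(\lambda^2\ell^{-1-m})$, of sums as in (3.1). In these sums $i+j=n-1$ and
$$A_Q=G^*\alpha_QG,\qquad B_Q=G^*\alpha'_QX\ \text{ or }\ X\alpha'_QG,\qquad|\alpha_Q|,|\alpha_Q'|\le1_{5Q}.$$
Summing over dyadic annuli around $x_0$ shows that $\|\Gamma\omega\Gamma\|\lesssim M$. Factor each resolvent as $\Gamma O\Gamma$ or $\Gamma O^*\Gamma$, and use (3.2) and $\|\Gamma\|^2\le\eta^{-1}$. This gives
$$[A]\lesssim\eta^{-1}(M\ell/\eta)^{1/2},\qquad[B]\lesssim M\eta^{-1}(M\ell/\eta)^{1/2}.$$
Because $\sum_\ell\ell^{-m}<\infty$, these terms total $O_n(\lambda^2M^2\eta^{-3}\operatorname{Tr}X^{n-1})$.

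Let $\zeta=\zeta_0+\lambda^2M\eta^{-2}+\lambda M\eta^{-3/2}$. Under the hypotheses of (3.4), $\zeta\prec\eta^{-1}$. We have shown that
$$\mathbb E\operatorname{Tr}X^{n+1}\le C_n\,\mathbb E\operatorname{Tr}(\zeta X^n+\zeta^2X^{n-1}).$$
Apply Young's inequality to each eigenvalue, in the form $C_n(\zeta x^n+\zeta^2x^{n-1})\le\frac12x^{n+1}+C_n'\zeta^{n+1-d}x^d$. It follows that
$$\mathbb E\|X\|^{n+1}\lesssim_n\mathbb E[\zeta^{n+1-d}\operatorname{Tr}X^d]\lesssim_n\lambda^{-1}\eta^{-(n+1)-d}.$$
Since $n$ is arbitrary, (3.4) follows.

**Step 3: all cubes at once.** Under the hypotheses of (3.4), we show that
$$\sup_Q\frac{\|1_QG\|^2}{\operatorname{side}(Q)}\prec\eta^{-1}. \tag{3.5}$$
For cubes of side at least $\eta^{-1}$ this is trivial. By enlarging the other cubes, we may assume that they have integer center $x_0$ and integer side $L\ge L_0$. Then $1_Q\lesssim L\omega$, so (3.4) handles the polynomially many cubes with $|x_0|\le\Lambda^2$.

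For the remaining cubes, write $G=G_0-G_0\lambda UG$. Step 1 with $V=0$ gives $\|1_QG_0\|^2\lesssim L/\eta$. These cubes are at distance at least $\Lambda$ from $\operatorname{supp}\chi$. Commuting $G_0$ with a cutoff on scale $\Lambda$ gives $\|1_QG_01_{\operatorname{supp}\chi}\|\lesssim\Lambda^{-1}\eta^{-2}$, so the second term is negligible. This proves (3.5).

**Step 4: induction.** The spectral theorem gives
$$M(E+i\eta)\le\frac{\eta'}\eta M(E+i\eta')\qquad(\eta\le\eta'), \tag{3.6}$$
$$\|1_Q\Gamma\|^2\lesssim1+\sum_{\eta'=2^i\eta\le1,\ i\geq 0}\eta'\,\|1_QG(E+i\eta')\|^2. \tag{3.7}$$
Let $\eta_j=\max(\lambda^{j\gamma},\lambda^{2-2\gamma})$. Suppose that $M\prec1$ for $\eta\in[\eta_j,1]$; this is trivially true for $j=0$. By (3.6), $M\prec\lambda^{-\gamma}$ for $\eta\in[\eta_{j+1},1]$. Then (3.5) and (3.7) give $M\prec1$ on that range.

After finitely many steps, $M\prec1$ for all $\eta\ge\lambda^{2-2\gamma}$. By (3.6), $M\prec\lambda^{-2\gamma}q$ for all $\eta\geq\lambda^3$. Since $\gamma$ is arbitrary, $M\prec q$.

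Finally, $M(E+i\eta)\le2M(E'+i\eta)$ when $|E-E'|\le\eta$. The supremum over $E\in I$ therefore reduces to a grid of polynomial size. ∎

Outside $I$, a crude bound will suffice.

**Lemma 3.2.** On $\Omega_0$, for all $E\in\mathbb R$ and $\eta\le\lambda^2$, we have $M(z)\lesssim\lambda^{3/8}\eta^{-1}$.

*Proof.* Let $s=\lambda^{3/4}$ and $P=1_{\{|H-E|\le s\}}$. Then $\|(H_0-E-is)P\|\le3s$. Enclose $Q$ in a slab of width $\ell=\operatorname{side}(Q)$. Take the Fourier transform along the slab, and use the Hilbert–Schmidt norm across it:
$$\|1_QG_0(E+is)\|^2\lesssim\ell\sup_{E'\in\mathbb R}\int_{\mathbb R}\frac{dk_1}{(k_1^2/2-E')^2+s^2}\lesssim\ell s^{-3/2}.$$
Thus $\|1_QP\|^2\lesssim\ell s^{1/2}$. The lemma follows from $\|1_Q\Gamma\|^2\le\eta^{-1}\|1_QP\|^2+s^{-1}$. ∎

## 4. Waves do not concentrate on curves

Let
$$w(x)=\langle x\rangle^{-1-m},\qquad \mathcal E(\rho)=\int\rho\,(w*\rho),\qquad \beta=\frac m{16d}.$$
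The kernel $w$ is a positive mixture of Gaussians. Hence $\mathcal E^{1/2}$ is a Hilbert seminorm on real $L^1$ functions, and it is monotone on nonnegative ones.

**Lemma 4.1.** On $\Omega_0$, for $E\in I$, $\lambda^3\le\eta\le1$ and $\|u\|_z\le1$,
$$\|w*|u|^2\|_\infty\lesssim M,\qquad\mathcal E(|u|^2)\lesssim M\eta^{\beta-1}. \tag{4.1}$$
Consequently, for any four functions,
$$\iint w(x-x')\,|u_1u_2|(x)\,|u_3u_4|(x')\,dx\,dx'\lesssim M\eta^{\beta-1}\prod_{j=1}^4\|u_j\|_z. \tag{4.2}$$

The point is the gain $\eta^\beta$. The mass bounds in (2.1) alone would allow a density on a tube of unit width and length $\eta^{-1}$, whose energy is of order $\eta^{-1}$.

*Proof.* By (2.1) and a sum over dyadic annuli, the first bound in (4.1) holds. In the same way,
$$\int_{|x-x'|>\ell}w(x-x')|u(x')|^2dx'\lesssim M\ell^{-m}\qquad(\ell\ge1). \tag{4.3}$$

Let $r=\eta^{-1/4}$, so that $r\|\lambda U\|_\infty\le1$. The part $1_{\{|H-E|>1/r\}}u$ has squared $L^2$ norm at most $r$. By the first bound in (4.1), its energy is $O(Mr)$, which is acceptable. We may therefore assume that $u=1_{\{|H-E|\le1/r\}}u$.

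Put $v=r(H_0-E)u=r(H-E)u-r\lambda Uu$, and for $Q\in\mathcal Q_r$ let
$$\mu_Q=\int_{3Q}(|u|^2+|v|^2).$$
Since $\|r(H-E)u\|_z\le1$, (2.1) gives $\mu_Q\lesssim Mr$ and $\sum_Q\mu_Q\lesssim\eta^{-1}$.

Let $p=2(d+1)/(d-1)\in(2,6]$. The Stein–Tomas theorem [23] states that the Fourier extension operator of the unit sphere maps $L^2(S^{d-1})$ to $L^p(\mathbb R^d)$. It implies
$$\|f\|_{L^p}\lesssim r^{-1/2}\|f\|+r^{1/2}\|(H_0-E)f\|. \tag{4.4}$$
Indeed, for frequencies near $\{e(k)=E\}$, apply the theorem on each sphere and use Cauchy–Schwarz in the radius with weight $r^{-2}+(e(k)-E)^2$. For the other frequencies, use $H^1\subset L^p$.

Apply (4.4) to $f=\phi u$, where $\phi$ is a cutoff on scale $r$, equal to $1$ on $Q$ and supported in $2Q$. By (2.2), $\|(H_0-E)\phi u\|\lesssim r^{-1}\mu_Q^{1/2}$. Hence $\|u\|_{L^p(Q)}^2\lesssim\mu_Q/r$, and
$$\|u\|_{L^p}^p\lesssim\sum_Q(\mu_Q/r)^{p/2}\lesssim\frac{M^{p/2-1}}{r\eta}.$$

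For unit cubes $B\in\mathcal Q_1$, let $n_B=\int_B|u|^2$. Then $n_B\le M$, $\sum n_B\le\eta^{-1}$ and $\sum n_B^{p/2}\le\|u\|_{L^p}^p$. It follows that $\sum n_B^3\lesssim M^2/(r\eta)$. By Cauchy–Schwarz, $\sum n_B^2\lesssim Mr^{-1/2}\eta^{-1}$.

Now split the energy at distance $\ell$ and use (4.3):
$$\mathcal E(|u|^2)\lesssim\ell^d\sum_Bn_B^2+M\ell^{-m}\eta^{-1}\lesssim M\eta^{-1}\big(\ell^dr^{-1/2}+\ell^{-m}\big).$$
The choice $\ell=r^{1/(4d)}$ proves (4.1).

For (4.2), normalize $\|u_j\|_z=1$, use $2|u_iu_j|\le|u_i|^2+|u_j|^2$, and apply Cauchy–Schwarz for $\mathcal E$. ∎

## 5. The local law

**Proposition 5.1.** For $\lambda^3\le\eta\le\lambda^2$ and $\ell\ge1$,
$$\sup_{E\in I}\,\sup_Q\|1_Q(G-G_0)1_Q\|\prec(q\ell)^C\lambda^c, \tag{5.1}$$
where $Q$ ranges over the cubes of side $\ell$ that meet $\operatorname{supp}\chi$. Consequently, for $S\in\mathcal S^{-1-m}$,
$$\sup_{E\in I}\|(S\circ(G-G_0))\chi\|\prec q^C\lambda^c. \tag{5.2}$$

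*Proof.* Proposition 3.1 also applies to $V=0$, so the left side of (5.1) is $\prec q\ell$. We may therefore assume $\ell\le\lambda^{-1}$. It suffices to treat a fixed $E$ and a fixed cube $Q$ with center $|x_0|\le3\Lambda$. Indeed, cubes can be enlarged to have integer centers, and the resolvents are $\eta^{-2}$-Lipschitz in $E$.

Let $1\le L\le\lambda^{-1}$ and $\Theta=q\ell L$. Let $f,f'$ be deterministic smooth functions supported in $2Q$, with $L^2$ norms at most $1$ and $H^1$ norms $O(L)$.

**Step 1: the derivative of the resolvent.** We show, for every $\eta\in[\lambda^3,1]$, that
$$\langle f',G^2f\rangle\prec\Theta^C\eta^{\beta/2-1}. \tag{5.3}$$

Put $\tilde x=x-x_0$, $A=\frac12(\tilde x\cdot D+D\cdot\tilde x)$, $u=Gf$ and $u'=G^*f'$. By Proposition 3.1, the vectors $u$, $u'$, $GAf$ and $G^*Af'$ have $\|\cdot\|_z$ norm $\prec\Theta^C$. We have $\tilde x_ju=G(\tilde x_jf-\partial_ju)$ and $\|\nabla u\|\lesssim\|u\|+1$ on $\Omega_0$. Therefore
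$$\|\tilde x_ju\|_z+\|Gu\|_z+\|G^*u'\|_z\prec\Theta^C\eta^{-1}. \tag{5.4}$$

The dilation identity reads $i[H,A]=2H-\lambda(Y+U_1)$, where
$$Y=\chi\,\tilde x\cdot\nabla V,\qquad U_1=(2\chi+\tilde x\cdot\nabla\chi)V,\qquad\|U_1\|_\infty\prec1 .$$
Define
$$Z=2z\langle f',G^2f\rangle+2\langle f',Gf\rangle-i\langle Af',Gf\rangle+i\langle f',GAf\rangle. \tag{5.5}$$
Evaluating the dilation identity between $u'$ and $u$ gives $Z=F+\int YK$, with
$$K=\lambda\overline{u'}u,\qquad F=\lambda\langle u',U_1u\rangle\prec\Theta^C\lambda\eta^{-1}.$$

We apply Lemma 2.1, with $\mathsf C(x,x')=\chi(x)\,(x-x_0)\cdot\nabla R(x-x')$. Differentiating $u$ and $u'$ gives
$$\mathrm{Div}=-\lambda^2\iint\chi(x)\chi(x')\,(x-x_0)\cdot\nabla R(x-x')\Big[\overline{u'(x)}G(x,x')u(x')+\overline{u'(x')}G(x',x)u(x)\Big]dx\,dx'.$$
Exchange $x$ and $x'$ in the second term. Since $\nabla R$ is odd, the two large weights combine to $x-x'$. Hence
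$$\mathrm{Div}=-\lambda^2\big\langle\chi u',\big((x\cdot\nabla R)\circ G\big)\chi u\big\rangle .$$
As $x\cdot\nabla R\in\mathcal S^{-m}$, (2.5) and $\lambda^2\le q\eta$ give $\mathrm{Div}\prec\Theta^C\eta^{m-1}$.

To estimate $\mathrm{Cross}$, differentiate the expression (5.5). This bounds $|\mathcal D_{x'}Z|$ by a constant times a sum of terms $\lambda|u_3u_4|(x')$, where $(u_3,u_4)$ is one of
$$(u',Gu),\quad(G^*u',u),\quad(u',u),\quad(G^*Af',u),\quad(u',GAf).$$
In each case $\|u_3\|_z\|u_4\|_z\prec\Theta^C\eta^{-1}$. Also $|\mathsf C(x,x')|\lesssim|\tilde x|\,w(x-x')$. Apply (4.2) with $u_1=\tilde x_ju$ and $u_2=u'$, and use (5.4):
$$\mathrm{Cross}\prec\Theta^C\lambda^2\eta^{\beta-3}\le\Theta^{C+1}\eta^{\beta-2}.$$

Since $\lambda\le\eta^{1/3}$, Lemma 2.1 gives $Z\prec\Theta^C\eta^{\beta/2-1}$. The last three terms of (5.5) are $\prec\Theta^C$, and $|z|\gtrsim1$. This proves (5.3).

**Step 2: integration in $\eta$.** At height $\lambda^{1/4}$, the resolvent identity gives $\|G-G_0\|\prec\lambda^{1/2}$. We have $\partial_zG=G^2$, and (5.3) also holds for $G_0$. Integrating from that height down to $\eta$, we obtain
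$$\langle f',(G-G_0)f\rangle\prec\Theta^C\lambda^{\beta/8}. \tag{5.6}$$

**Step 3: operator norm.** Let $0\le\phi\le1$ be a smooth cutoff on scale $\ell$, equal to $1$ on $Q$ and compactly supported in the interior of $2Q$. Let $\Pi$ be the projection of $L^2(2Q)$ onto the periodic exponentials of frequency at most $L$. Its rank is $O((L\ell)^d)$. Applying (5.6) to each matrix entry gives
$$\|\Pi\phi(G-G_0)\phi\Pi\|\prec\Theta^C\lambda^{\beta/8}.$$
By (2.1) and (2.2),
$$\|(1-\Pi)\phi G\phi\|\le L^{-1}\|\phi G\phi\|_{L^2\to H^1}\prec q\ell/L .$$
The same holds for $G^*$, $G_0$ and $G_0^*$. Thus
$$\|\phi(G-G_0)\phi\|\prec q\ell/L+(q\ell L)^C\lambda^{\beta/8}.$$
Taking $L$ to be a sufficiently small power of $1/\lambda$ proves (5.1).

Finally, by (2.4), the left side of (5.2) is
$$\prec\sum_\ell\ell^{-1-m}\min\big((q\ell)^C\lambda^c,\ q\ell\big).$$
Splitting this sum at a small power of $1/\lambda$ proves (5.2). ∎

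## 6. Proof of Theorem 3

### 6.1 The collision symbol

Fix a real $g\in C_c^\infty(0,\infty)$ equal to $1$ near $I$. For $y\in\mathbb R^d$, let $S_y=R(\cdot-y)-R$. This function belongs to $\mathcal S^{-1-m}$, with constants $O(\langle y\rangle^C)$. The operator $S_y\circ G_0(z)$ is the Fourier multiplier with symbol
$$\sigma_y(k,z)=(2\pi)^{-d}\int\hat R(k-k')\,\frac{e^{iy\cdot(k'-k)}-1}{e(k')-z}\,dk' .$$

We use the free limiting absorption principle [1, 24]. It states that, for $s>1/2$, the map $z\mapsto\langle x\rangle^{-s}G_0(z)\langle x\rangle^{-s}$ is bounded and Hölder continuous in operator norm when $\operatorname{Re}z$ lies in a compact subset of $(0,\infty)$ and $0<\operatorname{Im}z\le1$.

Take $s=1/2+m/4$. By (2.4) and translation invariance, the scale-$\ell$ piece of $\sigma_y$ is bounded and Hölder continuous in $z$, with constants $O(\langle y\rangle^C\ell^{-m/2})$. As a function of $k$, it has Fourier support in a ball of radius $2\ell$. By Bernstein's inequality its $k$-gradient is $O(\langle y\rangle^C\ell^{1-m/2})$. Interpolating and summing over $\ell$ shows that $\sigma_y$ is bounded and Hölder continuous in $(k,z)$, up to the real axis, with constants $O(\langle y\rangle^C)$.

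In particular,
$$b_y(k)=g(e(k))\,\sigma_y(k,e(k)+i0)$$
is bounded and Hölder continuous, with constants of the same size. Moreover,
$$|\sigma_y(k,z)-b_y(k)|\lesssim\langle y\rangle^C|e(k)-z|^c\qquad(E\in I,\ k\in\mathbb R^d). \tag{6.1}$$

By (1.2), $\hat R(k-k')(e^{iy\cdot(k'-k)}-1)$ is $O(|y||k-k'|^{m+1-d})$. It is therefore uniformly integrable over the spheres $|k'|=r$ for $r$ near $|k|$. The convergence of the Poisson kernel to the Dirac mass then gives
$$-ib_y+i\overline{b_{-y}}=\Psi_y,\qquad\text{where}\quad\Psi_y(k):=g(e(k))\,e^{-iy\cdot k}\mathcal L(e^{iy\cdot k}). \tag{6.2}$$

### 6.2 Estimates on the wave

Let $\psi$ satisfy (1.5), and put $\psi_s=e^{-isH}\psi$. Fix $\eta\in[\lambda^3,\lambda^2]$ and $\tau\in[0,\eta^{-1}]$.

On $\Omega_0$, conservation of energy and the identity $i[H,x]=D$ give
$$\|\nabla\psi_s\|\lesssim1,\qquad\||x|\psi_s\|\lesssim\lambda^{-3}+s. \tag{6.3}$$
For $\phi\in C_c^\infty(\mathbb R)$, Duhamel's formula gives $\|\phi(H)-\phi(H_0)\|\prec\lambda$. Fix an interval $J'$ with $J\Subset J'\Subset I$. Then
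$$\|(1-g(H_0))\psi_s\|\prec\lambda,\qquad\|1_{\mathbb R\setminus J'}(H)\psi\|\prec\lambda. \tag{6.4}$$

Let $u_E=G(z)\psi=i\int_0^\infty e^{izs}\psi_s\,ds$. By the spectral theorem and (6.4),
$$\int_{\mathbb R}\|u_E\|^2dE\le\frac\pi\eta,\qquad\int_I\|u_E\|_z^2\,dE\lesssim\log\frac1\eta,\qquad\int_{\mathbb R\setminus I}\|u_E\|^2dE\prec q. \tag{6.5}$$

**Lemma 6.1.** The occupation density $\rho(x)=\int_0^\tau|\psi_s(x)|^2ds$ satisfies
$$\|w*\rho\|_\infty\prec q,\qquad\mathcal E(\rho)\prec q^2\eta^{\beta-1}.$$

*Proof.* By Plancherel's theorem in time, $\rho(x)\lesssim\int|u_E(x)|^2dE$. For the part $E\in I$, use Lemma 4.1, Proposition 3.1, the second bound in (6.5), and Minkowski's inequality for $\mathcal E^{1/2}$. The part $E\notin I$ has $L^1$ norm $\prec q$, and $w\le1$. ∎

The next lemma removes the memory from the evolution. Define
$$\Xi_y(s)=\int_0^s\big(S_y\circ e^{-i(s-s')H}\big)\chi\psi_{s'}\,ds' .$$

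**Lemma 6.2.** For every time-independent operator $B$ with $\|B\|\le1$,
$$\lambda^2\int_0^\tau\big\langle B\psi_s,\ \Xi_y(s)+ib_y(D)\psi_s\big\rangle\,ds\prec(q\langle y\rangle)^C\lambda^c .$$

*Proof.* Since $\Xi_y$ is a convolution in time,
$$\int_0^\infty e^{izs}\big(\Xi_y(s)+ib_y(D)\psi_s\big)ds=-r_E,\qquad r_E:=\big[(S_y\circ G)\chi-b_y(D)\big]u_E .$$
Since $\eta\tau\le1$, the spectral theorem gives $\|\int_0^\tau e^{i\bar zs}\psi_s\,ds\|\le4\|u_E\|$. By Parseval's identity, it therefore suffices to bound
$$\lambda^2\int_{\mathbb R}\|u_E\|\,\|r_E\|\,dE .$$

For $E\notin I$, Lemma 3.2 and (2.5) give $\|r_E\|\lesssim\langle y\rangle^C\lambda^{3/8}\eta^{-1}\|u_E\|$. By (6.5), these energies contribute $\prec\langle y\rangle^Cq^2\lambda^{3/8}$.

For $E\in I$, write
$$r_E=(S_y\circ(G-G_0))\chi u_E+\sigma_y(D,z)(\chi-1)u_E+\big(\sigma_y(D,z)-b_y(D)\big)u_E .$$
The first term contributes $\prec(q\langle y\rangle)^C\lambda^c$, by (5.2) and (6.5). The second is negligible, because (6.3) gives $\|(1-\chi)u_E\|\lesssim\lambda^{14}$.

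By (6.1), the third term has norm $\lesssim\langle y\rangle^C\|(H_0-z)u_E\|^c\|u_E\|^{1-c}$. Since $(H_0-z)u_E=\psi-\lambda Uu_E$, we have $\int_I\|(H_0-z)u_E\|^2dE\prec q$. By Hölder's inequality, this term contributes
$$\prec\langle y\rangle^C\lambda^2q^{c/2}\eta^{c/2-1}\le\langle y\rangle^Cq^2\lambda^c .$$
This completes the proof. ∎

### 6.3 One Fourier mode of the Wigner transform

Let $T=T_{\xi,y}=e^{i(\varepsilon\xi\cdot x+y\cdot D)}$. This operator is unitary, and for any function $\phi$,
$$T\phi(x)=\phi(x+y)T,\qquad\phi(D)T=T\phi(D+\varepsilon\xi).$$
Put
$$h(k)=i\,\xi\cdot k\,g(e(k))+\Psi_y(k),\qquad\Theta=q\langle(\xi,y)\rangle .$$
By Section 6.1, $h$ is bounded and Hölder continuous, with constants $O(\langle(\xi,y)\rangle^C)$.

**Proposition 6.3.** We have
$$Z:=\langle\psi_\tau,T\psi_\tau\rangle-\langle\psi,T\psi\rangle-\varepsilon\int_0^\tau\langle\psi_s,Th(D)\psi_s\rangle\,ds\prec\Theta^C\lambda^c. \tag{6.6}$$

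*Proof.* Trivially $|Z|\lesssim\Theta^C$, so we may assume $|(\xi,y)|\le\lambda^{-1}$. We have
$$i[H,T]=iT\big(\varepsilon\xi\cdot D+\tfrac12\varepsilon^2|\xi|^2+\lambda(U(\cdot-y)-U)\big).$$
Set
$$Y=\chi\,(V(\cdot-y)-V),\qquad K(x)=i\lambda\int_0^\tau\overline{T^*\psi_s(x)}\,\psi_s(x)\,ds .$$
Then $\|U(\cdot-y)-U-Y\|_\infty\prec|y|/\Lambda$. Using also (6.3), (6.4) and $\varepsilon\tau\le q$, we get $Z=F+\int YK$, where
$$F+\varepsilon\int_0^\tau\langle\psi_s,T\Psi_y(D)\psi_s\rangle\,ds\prec\Theta^C\lambda. \tag{6.7}$$
We apply Lemma 2.1, with $\mathsf C(x,x')=\chi(x)S_y(x-x')$. Under a variation $v$ of $V$,
$$\dot\psi_s=-i\lambda\int_0^se^{-i(s-s')H}\chi v\,\psi_{s'}\,ds'. \tag{6.8}$$

*The term* $\mathrm{Div}$. We can write $\int YK$ in two ways:
$$i\lambda\int_0^\tau\langle T^*\psi_s,Y\psi_s\rangle\,ds=i\lambda\int_0^\tau\langle Y(\cdot+y)\psi_s,T\psi_s\rangle\,ds .$$
Use the first form when the derivative falls on the right factor $\psi_s$, and the second when it falls on the left one. Since $\mathbb EY(x+y)V(x')=-\chi(x+y)S_{-y}(x-x')$, formula (6.8) gives
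$$\mathrm{Div}=\lambda^2\int_0^\tau\Big(\langle\chi T^*\psi_s,\Xi_y(s)\rangle+\langle\Xi_{-y}(s),T\chi\psi_s\rangle\Big)ds .$$
By Lemma 6.2 we may replace $\Xi_{\pm y}(s)$ by $-ib_{\pm y}(D)\psi_s$. By (6.3) we may then drop the two factors $\chi$. Up to an error $\prec\Theta^C\lambda^c$, this leaves
$$\varepsilon\int_0^\tau\big\langle\psi_s,\,T\big(-ib_y(D)+i\overline{b_{-y}}(D+\varepsilon\xi)\big)\psi_s\big\rangle\,ds .$$
The Hölder continuity of $b_{-y}$, together with (6.2) and (6.7), now gives $F+\mathrm{Div}\prec\Theta^C\lambda^c$.

*The term* $\mathrm{Cross}$. We have $|K(x)|\le\lambda(\rho(x)+\rho(x-y))$ and $|S_y|\lesssim\langle y\rangle^Cw$. Hence
$$\int|\mathsf C(x,x')|\,|K(x)|\,dx\lesssim\lambda\langle y\rangle^C(w*\rho)(x').$$
For a deterministic bounded operator $B$ and $s\le\tau$, (6.8) and Cauchy–Schwarz give
$$|\mathcal D_{x'}\langle\psi_s,B\psi_s\rangle|\le\lambda\,\rho(x')^{1/2}\tilde\rho(x')^{1/2},$$
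where
$$\tilde\rho=\int_0^s\Big(|e^{i(s-s')H}B\psi_s|+|e^{i(s-s')H}B^*\psi_s|\Big)^2ds',\qquad\int\tilde\rho\le4\tau\|B\|^2 .$$
By its definition (6.6), $Z$ is a superposition of such expressions with $\|B\|\le1$, of total weight $O(\Theta^C)$. Cauchy–Schwarz in $x'$ and Lemma 6.1 therefore give
$$\mathrm{Cross}\lesssim\Theta^C\lambda^2\tau^{1/2}\big(\|w*\rho\|_\infty\,\mathcal E(\rho)\big)^{1/2}\prec\Theta^C\lambda^2\eta^{\beta/2-1}\le\Theta^{C+1}\lambda^\beta .$$
Lemma 2.1 proves (6.6). ∎

### 6.4 Conclusion

Take $\eta=\lambda^{2+\kappa}$, with $\kappa\in(0,1)$ to be chosen. Then $q\le2\lambda^{-\kappa}$.

The operator $\mathcal B$ acts on each energy shell separately, so $\mathcal Ba=g(e(k))\mathcal Ba$. Hence
$$\mathrm{Op}_\varepsilon(a)=\int\hat a\,T\,d\xi\,dy,\qquad\mathrm{Op}_\varepsilon(\mathcal Ba)=\int\hat a\,T\,h(D+\varepsilon\xi/2)\,d\xi\,dy .$$
For $N$ large, both operators have norm $O(\|a\|_N)$.

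Let $\Phi(t)=W_t(a)-W_0(a)-\int_0^tW_s(\mathcal Ba)\,ds$, computed with the truncated evolution. Apply Proposition 6.3 with $\tau=t/\varepsilon$, and use the Hölder continuity of $h$. This gives
$$\Phi(t)\prec\lambda^{c-C\kappa}\|a\|_N\qquad(0\le t\le\lambda^{-\kappa}).$$
The formula for $i[H,T]$ gives $\sup_t|\Phi'(t)|\prec\lambda^{-1}\|a\|_N$. A grid of mesh $\lambda^2$ then yields the same bound for $\sup_{t\le\lambda^{-\kappa}}|\Phi(t)|$.

It remains to remove the truncation. By Duhamel's formula, (6.3) and $\sup\langle x\rangle^{-1/2}|V|\prec1$,
$$\sup_{s\le\lambda^{-3}}\|\psi(s)-\psi_s\|\le\lambda\int_0^{\lambda^{-3}}\|(1-\chi)V\psi_s\|\,ds\prec\lambda\cdot\lambda^{-3}\cdot\Lambda^{-1/2}\lambda^{-3}=\lambda^5 .$$
Passing to the true evolution therefore changes $\Phi$ by $\prec\lambda^4\|a\|_N$, uniformly in $t\le\lambda^{-\kappa}$. Choose $\kappa$ so that $c-C\kappa\ge2\kappa$. Markov's inequality proves Theorem 3. ∎

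## 7. Proofs of Theorems 1 and 2

**Lemma 7.1.** The operator $\mathcal L$ maps $C_c^\infty(\mathcal X)$ continuously to itself. For each positive measure $\mu_0$ of mass at most one, (1.4) has a unique solution. The map $\mu_0\mapsto\mu_t$ is a contraction in total variation.

*Proof.* We truncate the kernel and argue by duality, as in [11]. Write $k=r\vartheta$ with $|\vartheta|=1$, and let
$$\mathcal L_na=(2\pi)^{1-d}r^{d-2}\int_{|\vartheta-\vartheta'|>1/n}\hat R(r(\vartheta-\vartheta'))\big(a(x,r\vartheta')-a(x,r\vartheta)\big)\,d\vartheta' .$$
Throughout the proof, $r$ stays in a compact subset of $(0,\infty)$.

Let $\Omega$ range over the rotation fields $k_i\partial_{k_j}-k_j\partial_{k_i}$. The commutators of $\Omega$ and of $r\partial_r$ with $\mathcal L_n$ have the same form as $\mathcal L_n$, with $\hat R$ replaced by $\Omega\hat R$ and by $(d-2+p\cdot\nabla)\hat R$ respectively. These functions again satisfy (1.2). Since $|\vartheta-\vartheta'|^{m+1-d}$ is integrable on the sphere, iteration proves the first assertion. It also gives, with $|a|_*=\max_\Omega\|\Omega a\|_\infty$,
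$$\|[\Omega,\mathcal L_n]a\|_\infty\lesssim|a|_*,\qquad\|(\mathcal L-\mathcal L_n)a\|_\infty\lesssim n^{-m}|a|_*. \tag{7.1}$$

The operator $k\cdot\nabla_x+\mathcal L_n$ generates a Markov semigroup $P^n_t$. Its Duhamel series around free transport shows that it preserves $C_c^\infty(\mathcal X)$. Let $a_t=P^n_ta$. Then $\|\nabla_xa_t\|_\infty\le\|\nabla_xa\|_\infty$, and
$$(\partial_t-k\cdot\nabla_x-\mathcal L_n)\,\Omega a_t=(\Omega k)\cdot\nabla_xa_t+[\Omega,\mathcal L_n]a_t .$$
By (7.1) and Gronwall's lemma, $|a_t|_*$ is bounded on bounded time intervals, uniformly in $n$.

Testing any solution against $a_{t-s}$ gives
$$\mu_t(a)-\mu_0(P_t^na)=\int_0^t\mu_s\big((\mathcal L-\mathcal L_n)a_{t-s}\big)\,ds=O(n^{-m}).$$
This proves uniqueness and the contraction property. For existence, take a subsequential vague limit of $\mu_0P^n_t$, using the Arzelà–Ascoli theorem and (7.1). ∎

We use three standard facts about Weyl quantization as $\varepsilon\to0$ [16, 25]. For test functions $a$ and $b$:

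- $\mathrm{Op}_\varepsilon(a)\mathrm{Op}_\varepsilon(b)=\mathrm{Op}_\varepsilon(ab)+O(\varepsilon)$ in operator norm;
- $\limsup\|\mathrm{Op}_\varepsilon(a)\|\le\|a\|_\infty$;
- limits of Wigner transforms of vectors of norm at most one are positive measures of mass at most one.

### Proof of Theorem 1

First suppose that $\psi$ satisfies (1.5) for a fixed $J$, and allow $\mu_0$ to have mass at most one.

Take any sequence $\lambda\to0$. By Theorem 3 and the Borel–Cantelli lemma, there is a subsequence along which, almost surely,
$$W_t(a)-W_0(a)-\int_0^tW_s(\mathcal Ba)\,ds\longrightarrow0$$
locally uniformly in $t$. This holds for a countable dense set of test functions $a$, and hence for all of them.

Fix such a realization. The functions $t\mapsto W_t(a)$ are uniformly Lipschitz up to a vanishing error. Every further subsequence therefore has a locally uniform limit point, and each limit point solves (1.4). By Lemma 7.1 it equals $\mu_t$. Since the original sequence was arbitrary, we obtain convergence in probability.

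For general data, let $\psi^\sharp=\phi_2(D)\phi_1(\varepsilon x)\psi$. Here $\phi_1\in C_c^\infty(\mathbb R^d)$ and $\phi_2\in C_c^\infty(\mathbb R^d\setminus\{0\})$ take values in $[0,1]$. For small $\lambda$, $\psi^\sharp$ satisfies (1.5). Its Wigner measure is $(\phi_1\phi_2)^2\mu_0$, and
$$\|\psi-\psi^\sharp\|^2\longrightarrow\int(1-\phi_1\phi_2)^2\,d\mu_0 .$$
Let $\phi_1,\phi_2\uparrow1$. Unitarity of the evolution and the contraction property in Lemma 7.1 finish the proof. ∎

### Proof of Theorem 2

Take $\kappa'=\kappa/3$, so that $t_0\delta^{-2}\le\lambda^{-\kappa}$ for small $\lambda$. The approximation just used, now at scale $\varepsilon\delta$, reduces the theorem to data satisfying (1.5). After renormalizing, we may still assume $\|\psi\|=1$ and $\mu_0(\mathcal X)=1$.

Since $R$ is radial, the Funk–Hecke formula shows that $\mathcal L$ acts on spherical harmonics of degree $j$ as multiplication by $-\nu_j(|k|)$. Here $\nu_j$ is defined like $\nu_1$, with $\vartheta\cdot\vartheta'$ replaced by the normalized zonal polynomial of degree $j$. By (1.2) and the nonvanishing assumption, $\nu_1$ and $\nu_2$ are smooth and positive on $(0,\infty)$.

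We use the classical Hilbert expansion. For $\varphi=\varphi(x,|k|)$ in $C_c^\infty(\mathcal X)$, set
$$\varphi_1=\frac{k\cdot\nabla_x\varphi}{\nu_1},\qquad\varphi_2=\frac{(k\cdot\nabla_x)^2\varphi-|k|^2\Delta_x\varphi/d}{\nu_1\nu_2},\qquad a(x,k)=(\varphi+\delta\varphi_1+\delta^2\varphi_2)(\delta x,k).$$
On each sphere, $\varphi_j$ is a spherical harmonic of degree $j$. Therefore
$$\delta^{-2}\mathcal Ba(x,k)=\big(\mathsf D\Delta_x\varphi+\delta\,k\cdot\nabla_x\varphi_2\big)(\delta x,k).$$
Moreover, $\|a\|_N$ is bounded uniformly in $\delta\le1$.

Put $\widetilde W_t(b)=W_{t/\delta^2}(b(\delta\,\cdot,\cdot))$. Theorem 3 applied to $a$ gives
$$\sup_{t\le t_0}\Big|\widetilde W_t(\varphi)-\widetilde W_0(\varphi)-\int_0^t\widetilde W_s(\mathsf D\Delta_x\varphi)\,ds\Big|\longrightarrow0\quad\text{in probability.}$$

The compactness argument in the proof of Theorem 1 applies. Each limit point is a family $\bar\mu_t$ of measures in $(x,|k|)$, of mass at most one, which solves $\partial_t\bar\mu=\mathsf D(|k|)\Delta_x\bar\mu$ weakly. By approximation we may test this equation against $e^{(t-s)\mathsf D\Delta_x}\varphi$. It follows that
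$$\bar\mu_t(\varphi)=\mu_0\big(e^{t\mathsf D\Delta_x}\varphi\big).$$
So the limit is unique, and $(\bar\mu_t)_{t\le t_0}$ is a tight family of probability measures.

It remains to allow test functions that do not depend on $k$. Let $\phi(x,|k|)\in C_c^\infty(\mathcal X)$ take values in $[0,1]$. Uniformly for $t\le t_0$, in probability,
$$\big\|(1-\mathrm{Op}_{\varepsilon\delta}(\phi))\,\psi(t/(\varepsilon\delta^2))\big\|^2\longrightarrow\bar\mu_t\big((1-\phi)^2\big).$$
By tightness, the right side is uniformly small for a suitable $\phi$. For $\varphi\in C_c^\infty(\mathbb R^d)$ we may therefore replace $\varphi(\varepsilon\delta x)$ by $\mathrm{Op}_{\varepsilon\delta}(\varphi\phi)$, with an arbitrarily small error. Letting $\phi\uparrow1$ proves the theorem. ∎

**Remark.** The Gaussian assumption and the condition $m>0$ are essential to this proof. Non-Gaussian media, such as the short-range low-density model of [8], are not treated. Neither is the acoustic wave equation considered in [6], nor are fields having only stationary increments, which would correspond to $\theta\in[1,2)$.
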